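\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\XX}{\mathbf{X}}
\newcommand{\tM}{\tilde M}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\End}{End}

\title{The Ambrose conjecture for arbitrary sub-Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complete, simply connected sub-Riemannian manifold is
determined by the Jacobi curves of the normal geodesics issuing from one
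point, each geodesic being followed only up to its first conjugate point.
The structure is just smooth and bracket generating: its rank and its growth
vector may vary, and abnormal minimizers are allowed. We also obtain a
sub-Riemannian Cartan lemma. The Riemannian case contains the recent solution
of Ambrose's problem by Lytchak and Petrunin.
\end{abstract}

\maketitle

\section{Introduction}

This paper shows that the \textbf{exponential map at a single point}
determines a \emph{sub-Riemannian manifold} up to covering, with no
assumption on the singularities of the exponential map, of the cut locus or
of the distribution.

\subsection{The Cartan lemma and the Ambrose conjecture}

Take two Riemannian manifolds with base points, and identify the tangent
spaces at those points by a linear isometry. Cartan's lemma says that if the
parallel translates of the curvature tensors agree along corresponding
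geodesics, then the two exponential maps pull the metrics back to the same
tensor. Small balls around the base points are then isometric. In 1956
Ambrose \cite{Am} asked whether the manifolds themselves are isometric, when
they are complete and simply connected. The difficulty is that the data do
not say which geodesics meet again at the cut locus.

In sub-Riemannian geometry the role of the curvature along a geodesic is
played by its \emph{Jacobi curve} \cite{AZ,ZL}, and the same question can be
asked. Here the cut and conjugate loci typically accumulate at the base
point, and there are no normal neighborhoods. Thus the difficulty in
Ambrose's question is already present in the \emph{local} statement.

\subsection{Statement of results}

A \textbf{sub-Riemannian manifold} is a connected $C^\infty$ manifold $M$ of
dimension $n$ with a Hamiltonian
\[
 H(\xi)=\tfrac12\sum_{a=1}^m\pair{\xi}{X_a}^2,\qquad \xi\in T^*M,
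\]
where $X_1,\dots,X_m$ are smooth vector fields whose iterated brackets span
every tangent space. This is the generality of \cite{ABB}. It covers all
Riemannian metrics, all bracket generating distributions with a metric, and
structures of variable rank. The Carnot--Carath\'eodory distance $d$ depends
only on $H$, and $M$ is \emph{complete} if its closed balls are compact. A
\textbf{local isometry} is a smooth local diffeomorphism whose cotangent
lift preserves the Hamiltonians. It need not respect the fields $X_a$.

Let $\Phi_t$ be the Hamiltonian flow of $H$. Its orbits project to the
\emph{normal geodesics}, and $\exp_p:T_p^*M\to M$ is the projection of
$\Phi_1|_{T_p^*M}$. We put $|\lambda|=\sqrt{2H(\lambda)}$, which is the
length of the geodesic $\exp_p(t\lambda)$, $0\le t\le 1$. The region before
the first conjugate locus is
\[
 V_1=\operatorname{int}\{\lambda\in T_p^*M:\
 d_{t\lambda}\exp_p\text{ is invertible for all }t\in(0,1]\}.
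\]
The inverse transpose of a linear isomorphism $A$ is written $A^{-T}$.

\begin{dfn}\label{related}
Let $(M,p)$ and $(\tM,\tilde p)$ be complete pointed sub-Riemannian
manifolds, and $L:T_p^*M\to T_{\tilde p}^*\tM$ a linear isomorphism with
$\tilde H\circ L=H$. Write $e=\exp_p$ and
$\tilde e=\exp_{\tilde p}\circ L$. The manifolds are
\textbf{$L$-related up to radius $r$} if $\tilde e\circ(e|_O)^{-1}$ is a
local isometry for every open set $O\subset V_1\cap\{|\lambda|<r\}$ on which
$e$ is injective. For $r=\infty$ we call them \textbf{$L$-related}.
\end{dfn}

\begin{theorem}[Ambrose conjecture]\label{main}
Let $(M,p)$ and $(\tM,\tilde p)$ be $L$-related. Then there are a pointed
sub-Riemannian manifold $(\hat M,\hat p)$ and pointed covering maps
$\pi:\hat M\to M$, $\tilde\pi:\hat M\to\tM$ which are local isometries and
satisfy $d_{\hat p}\tilde\pi=L^{-T}\circ d_{\hat p}\pi$.

If $M$ and $\tM$ are simply connected, there is therefore an isometry
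$\varphi:M\to\tM$ with $\varphi\circ\exp_p=\exp_{\tilde p}\circ L$ on all of
$T_p^*M$.
\end{theorem}

Following \cite{An}, we call $\hat M$ the \emph{synthesis} of the two
manifolds.

\begin{theorem}[Cartan lemma]\label{local}
Let $(M,p)$ and $(\tM,\tilde p)$ be $L$-related up to radius $r>0$. Then
there is a germ of local isometry $\varphi$ at $p$ with
$\varphi(p)=\tilde p$ and $d_p\varphi=L^{-T}$. It can be continued, as a
local isometry, along every horizontal curve from $p$ of length less
than~$r$.
\end{theorem}

The \emph{Jacobi curve} of $\lambda\in T_p^*M$ is the curve of Lagrangian
subspaces $J_\lambda(t)\subset T_\lambda(T^*M)$ obtained by applying
$d\Phi_{-t}$ to the vertical space at $\Phi_t(\lambda)$. In particular
$J_\lambda(0)=T_p^*M$. For a Riemannian metric, it carries the same
information as the operator $R(\cdot,\gamma')\gamma'$ translated back
to~$p$.

\begin{cor}[Jacobi curves are a complete invariant]\label{jacobi}
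Let $M$, $\tM$ be complete and simply connected, and let
$L:T_p^*M\to T_{\tilde p}^*\tM$ be a linear isomorphism with
$\tilde H\circ L=H$. The following are equivalent.
\begin{enumerate}
\item There is an isometry $\varphi:M\to\tM$ with $\varphi(p)=\tilde p$ and
$d_p\varphi=L^{-T}$.
\item For each $\lambda\in V_1$, the map $L$ extends to a linear symplectic
map $L_\lambda:T_\lambda(T^*M)\to T_{L\lambda}(T^*\tM)$ that takes
$J_\lambda(t)$ to $\tilde J_{L\lambda}(t)$ for $0\le t\le1$.
\end{enumerate}
\end{cor}

The proofs use two auxiliary results. We call a function \emph{flat} at a
point if its Taylor series there is zero.

\begin{theorem}\label{notflat}
The Jacobian determinant of $\exp_p$ is not flat at any point of $T_p^*M$.
\end{theorem}

\begin{theorem}\label{compact}
Let $C\subset M$ and $\tilde C\subset\tM$ be compact. The linear maps
$d_x\varphi$ and their inverses are uniformly bounded, over all germs of
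local isometries $\varphi$ with $x\in C$ and $\varphi(x)\in\tilde C$.
\end{theorem}

\subsection{Examples}

Consider the Heisenberg group, with
$X_1=\partial_x-\frac y2\partial_z$, $X_2=\partial_y+\frac x2\partial_z$ and
$p=0$. The geodesics with $|\lambda_z|\le1$ stay in
$\{|z|\le x^2+y^2\}$ up to time $1$. Multiply both fields by $1+b$, where $b$
is a smooth sum of bumps in $\{z>x^2+y^2\}$ that accumulate at $0$ and create
curvature. The germ at $p$ has changed, but the data on a neighborhood of
$0\in T_p^*M$ have not. So even Theorem \ref{local} cannot be proved by
working near the zero covector. The set $\{|\lambda|<r\}$ is an unbounded
cylinder.

In the same example, every invertible linear map of $T_0M$ that fixes
$\partial_x$ and $\partial_y$ preserves $H$, and these maps form a noncompact
group. Thus Theorem \ref{compact}, which is trivial for Riemannian metrics,
is not a matter of linear algebra. Nor does it follow directly from
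equicontinuity, since the domain of $\varphi$ may be arbitrarily small.

\subsection{Relation to previous results in the literature}

The Riemannian conjecture was proved for surfaces by Hebda \cite{He94} and
Itoh \cite{It}, and for generic metrics by Hebda \cite{He10}. Angulo
\cite{An,An2} treated a generic class of $3$-manifolds by building the
synthesis from the vectors up to the first conjugate locus, and Definition
\ref{related} is modelled on his. The general Riemannian case appeared very
recently in a paper of Lytchak and Petrunin \cite{LP}, who attribute the
solution to an AI system. They assume that the pulled back metrics agree on
the whole tangent space.

We take from \cite{LP} the plan of rolling one manifold on the other and
showing that the curvature of the rolling connection vanishes. Their proof of
the vanishing uses normal neighborhoods, convexity of small balls and
compactness of the unit sphere, none of which is available here. We use
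instead a penalized minimization, of the kind by which Rifford and Tr\'elat
\cite{RT} showed that normal geodesics reach a dense set. For the relation
between normal geodesics and connections on bundles see \cite{Gr16}. We need
no estimate on the set reached by abnormal curves, which can be large
\cite{LRT}.

There is also no Levi-Civita connection to roll with. Canonical connections
are known for structures of constant symbol \cite{Mo,Gr20}, and we replace
them by Lemma \ref{prolong} and Theorem \ref{compact}. Metric isometries are
smooth, by \cite{CL} for equiregular structures and by \cite{Iso} in general,
but we do not use this. At the zero covector, Theorem \ref{notflat} follows
from the existence of ample geodesics \cite{ABR}, which refines Agrachev's
theorem that $\exp_p$ has regular points \cite{Ag}. We know of no earlier
version of Theorems \ref{main} and \ref{local} for general smooth structures,
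even contact ones.

\subsection{Outline}

Section \ref{s:prelim} collects the results that we quote. Section
\ref{s:conj} proves Theorem \ref{notflat}. In Section \ref{s:iso} we find a
second order equation satisfied by all local isometries, and in Section
\ref{s:compact} we prove Theorem \ref{compact} by a blow-up. The main
theorems are proved in Section \ref{s:main}.

\section{Notation and preliminaries}\label{s:prelim}

We write $g=\sum_aX_a\otimes X_a:T^*M\to TM$ for the cometric. For a word
$I=(a_1,\dots,a_k)$ we put $|I|=k$ and
$X_I=[X_{a_1},[X_{a_2},\dots,X_{a_k}]]$.

\subsection{Controls and extremals}

The following facts are in \cite[Chapters 3, 4 and 8]{ABB}. They hold for
complete structures, and also for any finite family of compactly supported
vector fields.

A \emph{control} $u\in L^2([0,1],\RR^m)$ determines a \emph{horizontal curve}
$\gamma'=\sum u_aX_a(\gamma)$ from the base point. The map
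$\End(u)=\gamma(1)$ is smooth, and sequentially continuous for the weak
topology. A horizontal curve of length $\ell$ has a reparametrization with a
control of norm $\ell$. A curve of covectors $\mu(t)$ along $\gamma$ is
\emph{adjoint} if
\begin{equation}\label{adjoint}
 \frac{d}{dt}\pair{\mu}{X}=\sum_au_a\pair{\mu}{[X_a,X]}
 \quad\text{for every vector field }X .
\end{equation}
This is a linear ODE, and its solutions satisfy
\begin{equation}\label{dEnd}
 \pair{\mu(1)}{d_u\End(v)}=\int_0^1\sum_av_a\pair{\mu}{X_a}\,dt .
\end{equation}
The flow $\Phi_t$ is complete. Its orbits, or \emph{extremals}, are exactly
the adjoint curves with $u_a=\pair{\mu}{X_a}$. This $u$ is the control of
least norm for the projected curve.

The Liouville form $\theta$ satisfies $\Phi_t^*\theta=\theta+t\,dH$. Write
$\Phi_1(\lambda)=(e(\lambda),\xi(\lambda))$ for $\lambda\in T_p^*M$. This map
is a Lagrangian embedding, and
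\begin{equation}\label{gauss}
 \pair{\xi(\lambda)}{d_\lambda e(w)}=d_\lambda H(w),\qquad
 d_\lambda e(\lambda)=g\,\xi(\lambda).
\end{equation}
The first identity is the Gauss lemma, and the second gives the final
velocity of the geodesic.

\subsection{Three results from the literature}

\begin{theorem}[Agrachev; {\cite{Ag}, \cite[Chapter 11]{ABB}}]\label{smoothpts}
Let $M$ be complete and $p\in M$. There is an open dense set
$\Sigma\subset M$ such that each $y\in\Sigma$ is reached from $p$ by a unique
control of minimal norm. This control is a regular point of $\End$, and is
the control of an extremal with initial covector $\lambda(y)$. The map
$y\mapsto\lambda(y)$ is a diffeomorphism of $\Sigma$ onto an open subset of
$T_p^*M$.
\end{theorem}

The next statement is a consequence of the existence of privileged
coordinates.

\begin{theorem}[Bella\"iche; {\cite[\S4]{Be}, \cite[\S2.1]{Je}}]\label{flag}
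Let $\Delta^j_x$ be the span of the $X_I(x)$ with $|I|\le j$. A covector
annihilates $\Delta^j_x$ if and only if it equals $d_xf$ for a smooth
function with $f(y)=O(d(x,y)^{j+1})$. In particular, differentials of local
isometries preserve the spaces $\Delta^j$.
\end{theorem}

\begin{theorem}[Realization theorem; \cite{GS,Bl}]\label{realization}
Two homomorphisms from a finite dimensional real Lie algebra to the formal
vector fields at $0\in\RR^n$, both transitive at $0$ and with the same
isotropy subalgebra, are conjugate by a formal change of coordinates.
\end{theorem}

\section{Conjugate points}\label{s:conj}

Fix $p$, let $e=\exp_p$, and let $\delta=\det de$, computed in a
trivialization of $e^*TM$.

\begin{proof}[Proof of Theorem \ref{notflat}]
Take $\lambda_0\in T_p^*M$ and coordinates near $e(\lambda_0)$. Replace all
functions of $\lambda$ by their Taylor series at $\lambda_0$, and let $\KK$
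be the field of fractions of $\RR[[\lambda-\lambda_0]]$. A sum of squares
vanishes in $\KK$ only if every term does. We regard each $w\in\KK^n$ as a
derivation of $\KK$, and put
\[
 W=\{we:\ w\in\KK^n\}\subset\KK^n .
\]
We must show that $W=\KK^n$.

Since $(e,\xi)$ is Lagrangian, $\pair{w\xi}{ve}=\pair{v\xi}{we}$ for all
$v,w$. So $w\mapsto w\xi$ maps $\{w:we=0\}$ into the annihilator $W^\perp$.
This $\KK$-linear map is injective, because $(e,\xi)$ is an immersion, and
the two spaces have the same dimension. Hence every $\eta\in W^\perp$ is
$w\xi$ for some $w$ with $we=0$.

Such a $w$ preserves $W$, because $w(ve)=[w,v]e$. It also kills the entries
of $g\circ e$. By \eqref{gauss} we have $(g\circ e)\xi\in W$, and applying
$w$ we get $(g\circ e)\eta\in W$. Therefore
\[
 0=\pair{\eta}{(g\circ e)\eta}=\sum_a\pair{\eta}{X_a\circ e}^2 .
\]
As $\eta\in W^\perp$ is arbitrary, $X_a\circ e\in W$ for all $a$. If
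$X\circ e=ve$ and $X'\circ e=v'e$, then $[X,X']\circ e=[v,v']e$. So every
$X_I\circ e$ belongs to $W$, and these vectors span $\KK^n$.
\end{proof}

\begin{remark}
For $\lambda_0=0$ the proof uses only the germ of the structure at $p$. By
Borel's theorem, the conclusion then holds for \emph{formal structures}, that
is, for bracket generating families of formal vector fields.
\end{remark}

Let $P$ be the lowest order nonzero homogeneous term in the Taylor series of
$\delta$ at $0$, of degree $k$. If $P(\lambda)\ne0$, then
$\delta(t\lambda')=t^k(P(\lambda')+O(t))$ uniformly for $\lambda'$ near
$\lambda$. So the \emph{first conjugate time}
\[
 \tau(\lambda)=\inf\{t>0:\delta(t\lambda)=0\}
\]
lies in $(0,\infty]$, and $t\lambda\in V_1$ for $0<t<\tau(\lambda)$.

\begin{dfn}
A covector $\lambda\in T_p^*M$ is \textbf{generic} if $P(\lambda)\neq0$ and
the function $t\mapsto\delta(t\lambda)$ is not flat at any $t>0$.
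\end{dfn}

\begin{lem}\label{generic}
Almost every $\lambda\in T_p^*M$ is generic.
\end{lem}

\begin{proof}
Let $R$ be the radial vector field on $T_p^*M\setminus\{0\}$, and let $Z$ be
the set where $R^j\delta=0$ for all $j\ge0$. We need to see that the radial
projection of $Z$ to a sphere has measure zero.

By Theorem \ref{notflat}, $Z$ is covered by the countably many smooth
hypersurfaces
$\{\partial^\alpha\delta=0,\ d(\partial^\alpha\delta)\ne0\}$. By Sard's
theorem, the points where one of them is tangent to $R$ project to a null
set. Let $Y$ be the part of the hypersurface that is transversal to $R$. If
$Z\cap Y$ had positive measure in $Y$, all the functions $R^j\delta|_Y$ would
be flat at a density point of $Z\cap Y$. By transversality $\delta$ would be
flat there, which is impossible.
\end{proof}

\section{Local isometries}\label{s:iso}

\subsection{A second order equation}

We work in coordinates, and write $j^kg$ for the list of derivatives of $g$
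of order at most $k$. A \emph{formal isometry} between two formal structures
is a formal diffeomorphism, fixing the origin, that takes one cometric to the
other.

\begin{lem}\label{prolong}
Fix two pointed structures, smooth or formal, and an invertible matrix $A_0$.
There are an integer $k$ and a rational map $\Gamma$, regular at the triple
formed by the $k$-jets of the two cometrics and $A_0$, with the following
property. Every local or formal isometry $\varphi$, between any two
structures $g$ and $\tilde g$, satisfies
\begin{equation}\label{second}
 D^2\varphi=\Gamma\big(j^kg,\ (j^k\tilde g)\circ\varphi,\ D\varphi\big)
\end{equation}
wherever the arguments are close enough to that triple.
\end{lem}

\begin{proof}
Put $E(x,\xi)=\exp_x\xi$ for small $\xi$, and $S=E_x^{-1}E_\xi$, where the
subscripts denote Jacobian matrices. The Taylor coefficients of $S(x,\cdot)$
at $\xi=0$ are universal polynomials in the derivatives of $g$ at $x$. By
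Theorem \ref{notflat}, $\det S(x,\cdot)$ is a nonzero power series.

Let $A=D\varphi(x)$ and $B=A^{-T}$. Differentiating
$\varphi(E(x,\xi))=\tilde E(\varphi(x),B(x)\xi)$ gives
\[
 D\varphi(E)\,E_\xi=\tilde E_\xi B,\qquad
 D\varphi(E)\,E_x=\tilde E_xA+\tilde E_\xi\Lambda,
\]
where $\Lambda=\partial_x(B(x)\xi)$ is a matrix of linear forms in $\xi$.
Eliminating $D\varphi(E)$, we find
\begin{equation}\label{linear}
 \tilde S\Lambda S=\tilde SB-AS,\qquad
 S=S(x,\xi),\quad\tilde S=\tilde S(\varphi(x),B\xi).
\end{equation}
Both $\det S$ and $\det\tilde S$ are nonzero series in $\xi$, so the linear
map $\Lambda\mapsto\tilde S\Lambda S$ is injective. Its domain has finite
dimension. Hence, for the fixed data, it stays injective after truncating the
series at a suitable order, and the truncated map $\Pi$ is injective for all
nearby data too. If $b$ is the truncated right hand side of \eqref{linear},
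then $\Lambda=(\Pi^T\Pi)^{-1}\Pi^Tb$. This determines the $\partial_jB$, and
$\partial_jA=-A(\partial_jB)^TA$. In the formal case the same computation
takes place in $\RR[[x,\xi]]$.
\end{proof}

\begin{cor}\label{formal}
\begin{enumerate}
\item Let formal structures $g_i$, $\tilde g_i$ converge coefficientwise to
formal structures $g$, $\tilde g$. If $\varphi_i$ are formal isometries from
$g_i$ to $\tilde g_i$ and $D\varphi_i(0)$ tends to an invertible matrix, then
$\varphi_i$ converges coefficientwise to a formal isometry from $g$ to
$\tilde g$.
\item A formal isometry between real analytic structures is convergent.
\end{enumerate}
\end{cor}

\begin{proof}
Differentiating \eqref{second} expresses each Taylor coefficient of
$\varphi_i$ as a rational function of $D\varphi_i(0)$ and finitely many
coefficients of $g_i$ and $\tilde g_i$. This function is regular at the
limit, which gives (1). In (2), equation \eqref{second} shows that
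$(\varphi(tx),D\varphi(tx))$ is the formal solution of an analytic ODE in
$t$, with parameter $x$, whose right hand side vanishes for $x=0$. The true
solution at $t=1$ is analytic for small~$x$.
\end{proof}

\subsection{Continuation of isometries}

\begin{lem}\label{covering}
Let $\pi:\hat M\to M$ be a local isometry between sub-Riemannian manifolds
whose Hamiltonian flows are complete. Then $\pi$ is a covering map.
\end{lem}

\begin{proof}
Let $x\in M$. By Theorem \ref{notflat}, $\exp_x$ has a regular point
$\lambda$. Put $y=\exp_x\lambda$. Regularity means that $\Phi_1(T_x^*M)$ is
transversal to $T_y^*M$ at $\Phi_1(\lambda)$, so $-\Phi_1(\lambda)$ is a
regular point of $\exp_y$. Thus $\exp_y$ maps some open set $O$
diffeomorphically onto a connected neighborhood $U$ of $x$.

For $\hat y\in\pi^{-1}(y)$, identify $T^*_{\hat y}\hat M$ with $T_y^*M$. Then
$\exp_{\hat y}\circ(\exp_y|_O)^{-1}$ is a section of $\pi$ over $U$. Two such
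sections are equal or disjoint. Every point over $U$ lies on one of them, as
we see by lifting the corresponding geodesic backwards from that point. So
$U$ is evenly covered.
\end{proof}

The Riemannian version of the next lemma is classical \cite{My}.

\begin{lem}\label{analytic}
A formal isometry between complete, simply connected, real analytic
sub-Riemannian manifolds $N$ and $\tilde N$ is the Taylor series of a global
isometry.
\end{lem}

\begin{proof}
By Corollary \ref{formal} it defines an analytic germ. Let $\hat N$ be the
component of that germ in the space of germs of analytic local isometries. It
is a Hausdorff manifold with local isometries to $N$ and $\tilde N$. By Lemma
\ref{covering}, it is enough to continue every germ along every normal
geodesic.

Let $\varphi$ be an analytic local isometry on a connected open set $U$, with
cotangent lift $\varphi_\sharp$. Define
$F_t=\tilde\Phi_t\circ\varphi_\sharp\circ\Phi_{-t}$ on $\Phi_t(T^*U)$. This
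map preserves the Hamiltonians and the Liouville forms. The condition that
$dF_t$ send the vertical space at $\Phi_t(\zeta)$ to a vertical space is an
analytic equation in $(t,\zeta)\in\RR\times T^*U$. It holds near
$\{t=0\}$, where $F_t=\varphi_\sharp$, so it holds everywhere.

Hence, near $\Phi_t(\zeta)$, the map $F_t$ covers a local diffeomorphism
$\varphi_t$. Since it preserves the Liouville forms, it is the cotangent lift
of $\varphi_t$. The Hamiltonians are quadratic on the fibers and correspond
on an open set, so $\varphi_t$ is a local isometry. For $t'$ near $t$ we have
$F_{t'}=(\varphi_t)_\sharp$ near $\Phi_{t'}(\zeta)$. So the germs $\varphi_t$
continue $\varphi$ along the geodesic of $\zeta$.
\end{proof}

\section{Proof that differentials of local isometries are bounded}
\label{s:compact}

In this section we prove Theorem \ref{compact}. Choose $s$ so that brackets
of length at most $s$ span the tangent spaces near $C$ and near $\tilde C$.
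Adding zero fields, we may assume that both structures have $m$ generators.

\subsection{The nilpotent models}

Let $G$ be the simply connected free nilpotent group of step $s$, with Lie
algebra $\mathfrak g$ generated by left invariant fields $Y_1,\dots,Y_m$, and
let $d_G$ be the corresponding distance.

\begin{dfn}
A \textbf{model} is a quotient $N=K\backslash G$, where $K=\exp\mathfrak k$
for a subalgebra $\mathfrak k\subset\mathfrak g$ of codimension $n$. It
carries the projected fields $Y_a$ and the base point $o=K$. On
$T_o^*N=\mathfrak k^\perp\subset\mathfrak g^*$ we use the norm
$\|\lambda\|^2=\sum_{|I|\le s}\pair{\lambda}{Y_I}^2$.
\end{dfn}

A model is analytic and simply connected. Its distance is
$d(Kh,Kh')=\min_{k\in K}d_G(kh,h')$, so it is complete.

\begin{lem}\label{models}
There is $\kappa=\kappa(n,m,s)\ge1$ such that
$\|(d_o\varphi)^{-T}\|\le\kappa$ for every isometry $\varphi$ between models
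that preserves the base points.
\end{lem}

\begin{proof}
Let $\varphi_i:K_i\backslash G\to\tilde K_i\backslash G$ be such isometries,
and $B_i=(d_o\varphi_i)^{-T}$. We show that a subsequence of $B_i$ is
bounded.

We may assume that $\mathfrak k_i\to\mathfrak k$ and
$\tilde{\mathfrak k}_i\to\tilde{\mathfrak k}$ in the Grassmannian. The limits
are subalgebras, and define models $N$ and $\tilde N$. By the formula above,
the distances, viewed as functions on $G\times G$, converge locally
uniformly. For $h$ in a countable dense set $G_0\subset G$, write
$\varphi_i(K_ih)=\tilde K_i\tilde h_i$ with
$d_G(1,\tilde h_i)\le d_G(1,h)$. After a diagonal extraction,
$\tilde h_i\to\tilde h$. The rule $Kh\mapsto\tilde K\tilde h$ extends to a
distance preserving map $\varphi:N\to\tilde N$, which is open by invariance
of domain.

Let $\Sigma\subset N$ and $\tilde\Sigma\subset\tilde N$ be the sets of
Theorem \ref{smoothpts}. Then $\Sigma\cap\varphi^{-1}(\tilde\Sigma)$ is open
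and nonempty. So it contains $n$ points $y=Kh$, with $h\in G_0$, whose
covectors $\lambda(y)$ form a basis of $\mathfrak k^\perp$.

Fix one of them, with minimizing control $u$. Let $\gamma_i$ be a minimizer
from $o$ to $K_ih$, with minimizing control $u_i$. Then $\|u_i\|\to\|u\|$,
and every weak limit point of $u_i$ steers $o$ to $y$ in $N$. By uniqueness,
$u_i\to u$ strongly. The endpoint map of $G$ is transversal to the coset $Kh$
at $u$, hence to $K_ih$ at $u_i$ for large $i$. So the Lagrange multiplier of
$u_i$ exists, is unique, and converges to that of $u$. By \eqref{dEnd},
$\gamma_i$ is the projection of exactly one extremal, and its initial
covector $\lambda_i$ tends to $\lambda(y)$.

The same argument applies to the minimizers $\varphi_i\circ\gamma_i$, since
$\varphi(y)\in\tilde\Sigma$. Their initial covectors are $B_i\lambda_i$,
which therefore converge. Doing this for the $n$ chosen points shows that
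$B_i$ is bounded.
\end{proof}

\subsection{Rescaling}

The next lemma is a formal version of the scaling maps of Nagel, Stein and
Wainger \cite{NSW} (see also \cite{TW}). We include the proof.

\begin{lem}\label{rescale}
Let $x_i\in C$ and $\rho_i\to0^+$. Along a subsequence, there are coordinates
centered at $x_i$ in which the Taylor series of $\rho_iX_1,\dots,\rho_iX_m$
converge coefficientwise. Up to a formal change of coordinates, the limits
are the fields $Y_a$ of a model at its base point.
\end{lem}

\begin{proof}
Put $Z_I=\rho_i^{|I|}X_I$ for $|I|\le s$. Call a sequence of germs $f_i$ at
$x_i$ \emph{tame} if $Z_{I_1}\cdots Z_{I_k}f_i(x_i)$ is bounded in $i$, for
each $k\ge0$ and each choice of words. Tame sequences form an algebra, stable
under the $Z_I$, which contains every fixed smooth function defined near $C$.
We have
\[
 [Z_I,Z_J]=\sum_{|I'|\le s}c_{IJ}^{I'}Z_{I'}
\]
with tame coefficients. They are constants if $|I|+|J|\le s$, by the Jacobi
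identity. Otherwise they are $\rho_i$ times a tame sequence.

Among the $Z_I$, choose $n$ fields $W_1,\dots,W_n$ whose determinant at $x_i$
has the largest absolute value. Along a subsequence the chosen words do not
depend on $i$. Near $x_i$ we can write $Z_I=\sum_jc_I^jW_j$, and
$|c_I^j(x_i)|\le1$ by Cramer's rule. The identity
\[
 [Z_J,Z_I]=\sum_j(Z_Jc_I^j)W_j+\sum_jc_I^j[Z_J,W_j]
\]
expresses $Z_Jc_I^j$ as a polynomial in the two families of coefficients. By
induction on the number of derivatives, the $c_I^j$ are tame.

Use the coordinates $y$ given by $y\mapsto\exp(\sum y_jW_j)(x_i)$, where
$\exp$ is the time one flow. The partial derivatives of a function at $y=0$
are the symmetrized products of the $W_j$ applied to it at $x_i$. So tame
sequences have bounded Taylor coefficients. Moreover, by commuting factors,
each product $Z_{I_1}\cdots Z_{I_k}$ is a combination of symmetrized products
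of the $W_j$ with tame coefficients. It follows that the coordinate functions
$y_l$ are tame, and so are the components $Z_Iy_l$.

We can therefore extract a subsequence along which every $Z_I$ converges to a
formal field. The limits of the $W_j$ are a basis at $0$, and brackets of
length $s+1$ vanish in the limit. We get a transitive formal action of
$\mathfrak g$, and Theorem \ref{realization} identifies it with a model.
\end{proof}

\subsection{Proof of Theorem \ref{compact}}

For $0<\rho\le1$, define norms on the cotangent spaces over $C$, and likewise
over $\tilde C$, by
\[
 \|\xi\|_\rho^2=\sum_{|I|\le s}\rho^{2|I|}\pair{\xi}{X_I}^2 .
\]
For a germ $\varphi$ as in the theorem, put $B=(d_x\varphi)^{-T}$. Let
$D_\varphi(\rho)$ be the larger of the operator norms of $B$ and $B^{-1}$ for
these norms. It is continuous in $\rho$.

\medskip
\noindent\textbf{Claim.} \emph{If $\rho_i\to0$ and
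$D_{\varphi_i}(\rho_i)\to D<\infty$, then $D\le\kappa$.}
\medskip

Apply Lemma \ref{rescale} at $x_i$ and at $\varphi_i(x_i)$. In the resulting
coordinates the norms $\|\cdot\|_{\rho_i}$ converge to the norms of the two
models. So a subsequence of $D\varphi_i(0)$ has an invertible limit. Each
$\varphi_i$ is an isometry from $\rho_i^2g$ to $\rho_i^2\tilde g$. By
Corollary \ref{formal} the Taylor series of $\varphi_i$ converge to a formal
isometry between the models, and by Lemma \ref{analytic} this comes from a
global isometry. Lemma \ref{models}, applied to that isometry and to its
inverse, proves the claim.

By the claim, there is $\rho_0>0$ such that $D_\varphi(\rho)\ne2\kappa$ for
all $\varphi$ and all $\rho\le\rho_0$.

Now fix $\varphi$. The norm $\|\xi\|_\rho$ at $x$ is comparable, uniformly in
$\rho$, to $\sum_{j\le s}\rho^j\|\xi|_{\Delta_x^j}\|$, for any fixed norms on
the duals of the $\Delta_x^j$. The same is true at $\varphi(x)$. By Theorem
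\ref{flag}, $D_\varphi$ is bounded on $(0,1]$, so the claim gives
$\limsup_{\rho\to0}D_\varphi(\rho)\le\kappa$. By continuity,
$D_\varphi(\rho_0)<2\kappa$. This is the required bound, since $\rho_0$ does
not depend on $\varphi$. \qed

\section{Proof of the main theorems}\label{s:main}

\subsection{Main idea}

We lift the fields $X_a$ to the space of $1$-jets of maps from $M$ to $\tM$.
The point is to show that the lifted control system never leaves the closure
of the set of $1$-jets of local isometries. If it did, it would also leave
along the minimizer of a penalized energy. Such a minimizer has a free
endpoint, so it is a normal extremal, and we can arrange that its initial
covector is generic. The hypothesis then lets us compute it explicitly.

\subsection{The rolling connection}

Let $Q$ be the manifold of triples $z=(x,\tilde x,A)$, where
$A:T_xM\to T_{\tilde x}\tM$ is a linear isomorphism. Let $\GG\subset Q$ be
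the closure of the set of $1$-jets
$j^1\varphi(x)=(x,\varphi(x),d_x\varphi)$ of local isometries. At points of
$\GG$, the map $A^{-T}$ preserves the Hamiltonians.

Near any point of $Q$, Lemma \ref{prolong} defines a lift of vectors
$v\in T_xM$ to $T_zQ$, given in coordinates by
$v\mapsto(v,Av,\Gamma(v,\cdot))$. Gluing with a partition of unity, we obtain
a smooth linear lift $v\mapsto v^h$, with image a distribution $\DD$ of rank
$n$, such that:
\begin{itemize}
\item $v^h$ projects to $v$ in $M$ and to $Av$ in $\tM$;
\item the section $j^1\varphi$ is tangent to $\DD$ for every local isometry
$\varphi$.
\end{itemize}
By the second property and continuity, all vector fields $X$, $X'$ on $M$
satisfy
\begin{equation}\label{curvature}
 [X^h,X'^h]=[X,X']^h\qquad\text{at the points of }\GG .
\end{equation}

Assume from now on that $M$ and $\tM$ are $L$-related up to a finite radius
$r$. Let $\GG_r$ be the part of $\GG$ over
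$\bar B(p,r)\times\bar B(\tilde p,r)$. It is \emph{compact}, by Theorem
\ref{compact}. Define
\[
 \Psi:V_1\cap\{|\lambda|<r\}\to\GG_r,\qquad
 \Psi(\lambda)=\big(e(\lambda),\tilde e(\lambda),
 d_\lambda\tilde e\circ(d_\lambda e)^{-1}\big).
\]
Locally $\Psi=j^1\varphi\circ e$ for a local isometry $\varphi$, and so
\begin{equation}\label{dPsi}
 d\Psi(w)=(de(w))^h .
\end{equation}

\begin{lem}\label{start}
If $P(\lambda)\ne0$, then $\Psi(t\lambda)$ tends to
$z_0=(p,\tilde p,L^{-T})$ as $t\to0^+$.
\end{lem}

\begin{proof}
Let $B$ be the inverse transpose of the last component of $\Psi$, and write
$\tilde\Phi_1\circ L=(\tilde e,\tilde\xi)$. The Gauss lemma \eqref{gauss} and
$\tilde H\circ L=H$ give $B\xi=\tilde\xi$ on the domain of $\Psi$. In
coordinates near $p$ and $\tilde p$, it follows that
\[
 B\,d\xi+(dB)\,\xi=d\tilde\xi .
\]
Evaluate at $t\lambda$ and let $t\to0$. Then $\xi\to0$,
$d\xi\to\mathrm{Id}$ and $d\tilde\xi\to L$, while $dB$ stays bounded by
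\eqref{dPsi} and the compactness of $\GG_r$. Hence $B\to L$.
\end{proof}

In particular $z_0\in\GG_r$. Choose $\chi\in C_c^\infty(Q)$ equal to $1$ near
$\GG_r$, and put $\XX_a=\chi X_a^h$. From now on $\End$ is the endpoint map
of the fields $\XX_a$ from $z_0$, and \emph{extremals in $Q$} are the orbits
of the Hamiltonian $\frac12\sum\pair{\mu}{\XX_a}^2$. A covector
$\mu\in T_z^*Q$ induces a covector $\bar\mu\in T_x^*M$ by
$\pair{\bar\mu}{v}=\pair{\mu}{v^h}$. Testing \eqref{adjoint} on the fields
$X^h$ and using \eqref{curvature}, we obtain:

\begin{lem}\label{project}
If $\mu(t)$ is adjoint along a trajectory contained in $\GG_r$, then
$\bar\mu(t)$ is adjoint along the projected trajectory in $M$. \qed
\end{lem}

\subsection{Extremals in $Q$}

\begin{lem}\label{extremals}
Let $\mu_0\in T_{z_0}^*Q$ and $\lambda=\bar\mu_0$. If $|\lambda|<r$ and
$P(\lambda)\ne0$, then the extremal in $Q$ starting at $\mu_0$ projects to
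$\Psi(t\lambda)$ for $0<t<\min\{1,\tau(\lambda)\}$.
\end{lem}

\begin{proof}
Let $u_a(t)=\pair{\Phi_t\lambda}{X_a}$. By \eqref{dPsi} and Lemma
\ref{start}, $\Psi(t\lambda)$ is the trajectory from $z_0$ with control $u$.
Let $\mu(t)$ be the adjoint curve along it with $\mu(0)=\mu_0$. By Lemma
\ref{project}, $\bar\mu(t)$ solves the same linear ODE as $\Phi_t\lambda$,
with the same initial value. So $\bar\mu(t)=\Phi_t\lambda$, and
$\pair{\mu}{\XX_a}=u_a$. Thus $\mu$ is the extremal starting at $\mu_0$.
\end{proof}

For $f\in C^\infty(Q)$ bounded below, consider
\[
 F(u)=\tfrac12\|u\|^2+f(\End(u)) .
\]
It attains its minimum, by the weak continuity of $\End$. By \eqref{dEnd},
its gradient is
\begin{equation}\label{gradient}
 \nabla F(u)_a=u_a-\pair{\mu}{\XX_a},
\end{equation}
where $\mu$ is the adjoint curve with $\mu(1)=-df$. So at a minimizer $\mu$
is an extremal, and $u$ is smooth. The covector $\lambda=\bar\mu(0)$
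satisfies $|\lambda|=\|u\|$, since the Hamiltonian is constant along $\mu$.

\begin{lem}\label{minimizer}
Let $u$ be a minimizer of $F$ with $\|u\|<r$ and with $\lambda=\bar\mu(0)$
generic. Then $\tau(\lambda)\ge1$ and $\End(u)\in\GG_r$.
\end{lem}

\begin{proof}
The second statement follows from the first and Lemma \ref{extremals}.
Suppose that $T=\tau(\lambda)<1$, and take $w\ne0$ in the kernel of
$d_{T\lambda}e$. Choose a line of covectors at $z_0$, passing through
$\mu(0)$, that induce $\lambda+\varepsilon w$. Let $\mu^\varepsilon$ be the
corresponding extremals, with trajectories $z^\varepsilon$ and controls
$u^\varepsilon$. A dot will denote $\partial_\varepsilon$ at
$\varepsilon=0$.

For $0<t<T$ we have $t\lambda\in V_1$, so Lemma \ref{extremals} gives
$z^\varepsilon(t)=\Psi(t\lambda+t\varepsilon w)$ for small $\varepsilon$.
Hence
\begin{equation}\label{field}
 \dot z(t)=\big(t\,d_{t\lambda}e(w)\big)^h\qquad(0<t\le T),
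\end{equation}
the case $t=T$ by continuity. In particular $\dot z(T)=0$.

Let $v^\varepsilon$ equal $u^\varepsilon$ on $[0,T]$ and $u$ on $(T,1]$. Let
$f_T$ be the composition of $f$ with the flow of the control $u$ from time
$T$ to time $1$. Then $\mu(T)=-df_T$, and \eqref{dEnd} on $[0,T]$ gives
\[
 \frac{d}{d\varepsilon}F(v^\varepsilon)
 =\big\langle\mu^\varepsilon(T)+d_{z^\varepsilon(T)}f_T,\
 \partial_\varepsilon z^\varepsilon(T)\big\rangle=O(\varepsilon^2),
\]
because both factors vanish at $\varepsilon=0$. So the Hessian of $F$ at $u$
vanishes on $(\dot v,\dot v)$. It is positive semidefinite, so $\dot v$ lies
in its kernel.

We claim that $\dot v$ is smooth on $[0,1]$. Let $\nu(t)$ be the derivative,
in the direction $\dot v$, of the curve $\mu(t)\in T^*Q$ that appears in
\eqref{gradient}. It solves the linearized state and adjoint equations,
$\nu'=\alpha(t)\nu+\beta(t)\dot v$, which have smooth coefficients. The
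derivative of \eqref{gradient} in the direction $\dot v$ is zero, so
$\dot v=c(t)\nu$ with $c$ smooth. Thus $\nu$ solves a linear ODE with smooth
coefficients, and the claim follows.

As $\dot v=0$ on $(T,1]$, the smooth function $\dot u$ is flat at $T$. The
field $\dot z$ vanishes at $T$ and solves a linear ODE whose source is linear
in $\dot u$, so it is also flat at $T$. By \eqref{field},
$d_{t\lambda}e(w)$ is flat at $T$, and then so is $\delta(t\lambda)$. This
contradicts the genericity of $\lambda$.
\end{proof}

\begin{prop}\label{key}
If $\|v\|<r$, then $\End(v)\in\GG_r$.
\end{prop}

\begin{proof}
Suppose that $z=\End(v)\notin\GG_r$, and let $q=\dim Q$. Choose a
neighborhood $U$ of $z$ disjoint from $\GG_r$, and a bounded smooth map
$\zeta:Q\to\RR^q$ that restricts to coordinates on $U$. Choose a smooth
$f_0\ge0$ with $f_0(z)=0$ and $f_0\ge r^2$ outside $U$. For $b\in\RR^q$, let
$u$ be a minimizer of $F$ for $f=f_0+b\cdot\zeta$. If $b$ is small, the
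inequality $F(u)\le F(v)$ gives
\[
 \tfrac12\|u\|^2+f_0(\End(u))\le\tfrac12\|v\|^2+2|b|\sup|\zeta|
 <\tfrac12r^2 .
\]
So $\|u\|<r$ and $\End(u)\in U$.

Let $\Omega\subset T_{z_0}^*Q$ be the open set of initial covectors of
extremals that end over $U$ at time $1$. The equation
$\mu(1)=-df_0-b\cdot d\zeta$ defines a smooth map $\Theta:\Omega\to\RR^q$,
$\Theta(\mu(0))=b$, between spaces of the same dimension. By Lemma
\ref{generic} and Fubini's theorem, the $\mu_0\in\Omega$ for which
$\bar\mu_0$ is not generic form a null set. Its image under $\Theta$ is null.
Take a small $b$ outside this image. Then Lemma \ref{minimizer} applies to
$u$ and gives $\End(u)\in\GG_r$, a contradiction.
\end{proof}

\subsection{The synthesis}

\begin{proof}[Proof of Theorem \ref{local}]
Let $\hat M_r=\{\End(u):\|u\|<r\}$. Proposition \ref{key}, applied to
truncations of $u$, shows that the whole trajectory of such a control lies in
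$\GG_r$. There $\chi=1$, so the trajectory is the $\DD$-lift of the curve in
$M$ with control $u$.

For $\|u\|<r$, the image of $d_u\End$ is contained in $\DD$. Indeed, let
$\mu$ be an adjoint curve such that $\mu(1)$ annihilates $\DD$. Then
$\bar\mu\equiv0$ by Lemma \ref{project}, and $\mu(1)\circ d_u\End=0$ by
\eqref{dEnd}.

Let $z\in\hat M_r$ lie over $x\in M$. By Theorem \ref{notflat}, $\exp_x$ has
regular points arbitrarily close to $0$. To a control that reaches $z$,
append a very short geodesic with such a covector, and then the same geodesic
run backwards. After rescaling time we obtain a control $u_0$ with
$\|u_0\|<r$ and $\End(u_0)=z$, at which the endpoint map of $M$ is a
submersion. Let $\sigma$ be a smooth local right inverse of that map, with
$\sigma(x)=u_0$ and $\|\sigma\|<r$.

Then $\End\circ\,\sigma$ is a local section of $Q\to M$ through $z$. It is
tangent to $\DD$ and has values in $\hat M_r\subset\GG$. Tangency to $\DD$
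implies that it has the form $j^1\varphi$, and $\varphi$ is a local isometry
because $j^1\varphi$ lies in $\GG$. Two sections tangent to $\DD$ through the
same point agree near it, by uniqueness for the ODE that defines lifts of
curves. So each $z\in\hat M_r$ determines a germ of local isometry.

The germ at $z_0$ has the required differential. A horizontal curve from $p$
of length less than $r$ has a reparametrization with $\|u\|<r$. Its lift lies
in $\hat M_r$, and is locally contained in the sections above, again by
uniqueness of lifts. The corresponding germs give the continuation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Neither $\DD$ nor $z_0$ depends on $r$. Let $\hat M=\bigcup_r\hat M_r$ and
$\hat p=z_0$. The local sections just constructed are the charts of a
manifold structure on $\hat M$. It is Hausdorff, because it injects
continuously into $Q$. It is connected, because lifts of horizontal curves
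are continuous in these charts. With the fields $X_a^h$ it is a
sub-Riemannian manifold, and the projections $\pi$ and $\tilde\pi$ are local
isometries with $d_{\hat p}\tilde\pi=L^{-T}\circ d_{\hat p}\pi$.

By concatenation, every horizontal curve of $M$ lifts to $\hat M$ from every
point over its origin. This applies to normal geodesics, so the Hamiltonian
flow of $\hat M$ is complete. By Lemma \ref{covering}, $\pi$ and $\tilde\pi$
are covering maps. In the simply connected case,
$\varphi=\tilde\pi\circ\pi^{-1}$ is an isometry. Its cotangent lift
conjugates the Hamiltonian flows, so
$\varphi\circ\exp_p=\exp_{\tilde p}\circ L$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{jacobi}]
If (1) holds, take for $L_\lambda$ the differential of the cotangent lift of
$\varphi$.

Assume (2), and let $\lambda\in V_1$. The symplectic map
$d\tilde\Phi_1\circ L_\lambda\circ d\Phi_{-1}$ takes the vertical space at
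$\Phi_1(\lambda)$ to the vertical space at $\tilde\Phi_1(L\lambda)$. Call its
restriction $B:T^*_{e(\lambda)}M\to T^*_{\tilde e(\lambda)}\tM$. On the
quotients by the vertical spaces it induces $B^{-T}$. Since $L_\lambda$
extends $L$, we get $d_\lambda\tilde e=B^{-T}\circ d_\lambda e$.

The velocity of a curve of Lagrangian subspaces is a quadratic form on the
subspace, and is a symplectic invariant. For $J_\lambda$ at $t=1$, this form
is carried by $d\Phi_1$ to $-2H$ on $T^*_{e(\lambda)}M$
\cite[Chapter 15]{ABB}. Hence $\tilde H\circ B=H$. So the manifolds are
$L$-related, and Theorem \ref{main} gives (1).
\end{proof}

\section{Further questions}

The bound in Theorem \ref{compact} comes from a compactness argument. An
effective bound, in terms of finitely many derivatives of the fields, would
be a first step towards a stable version of Theorem \ref{main}.

The sign of $H$ was used in three places: in the sum of squares in Section
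\ref{s:conj}, in the metric arguments of Section \ref{s:compact}, and in the
minimization of $F$. We do not know what remains true for indefinite
cometrics, even if both exponential maps are assumed to be surjective.

\end{document}
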